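\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Disc}{Disc}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}

\begin{document}

\title[Gleason polynomials]{Arithmetic connectedness of Gleason polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The roots of the Gleason polynomial $G_{d,0,n}$ are the parameters $c$ for which $0$ has exact period $n$ under $x^d+c$. It is an old conjecture that $G_{2,0,n}$ is irreducible. We prove that the conjecture holds with ``connected'' in place of ``irreducible'': for every prime $d$ and every $n$, the spectrum of $\Z[c]/(G_{d,0,n})$ is connected. We also prove that two complementary factors must have a very large resultant. For $d=2$ it follows that a factor containing a proportion $s$ of the roots has root discriminant at most $2^{(s+o(1))n}$. Finally, we show that the Misiurewicz polynomial $G_{2,2,n}$ has at most two irreducible factors when $n$ is large. The main tool is the arithmetic Hodge index theorem on dynatomic curves.
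\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $d\geq 2$ and put $f_{c,d}(x)=x^d+c$. The only finite critical point of this polynomial is $0$, and we write its orbit as
$$a_i=a_i(c)=f_{c,d}^i(0)\in\Z[c],\qquad i\geq 0.$$
A parameter $c$ has \textbf{exact type} $\boldsymbol{(m,n)}$ if this orbit enters a cycle of length $n$ after exactly $m$ steps. The parameters with $m=0$ are the \textbf{centers} of the hyperbolic components, and those with $m\geq2$ are the \textbf{Misiurewicz points}. All of them are algebraic integers. The basic problem about their arithmetic was raised by Milnor \cite{Milnor}.

\begin{question}\label{q}
If $c_0$ and $c_1$ are two parameters of one exact type, are $c_0^{d-1}$ and $c_1^{d-1}$ conjugate over $\Q$?
\end{question}

This paper is mainly about centers. The polynomials that we need are the following.

\begin{definition}
The \textbf{Gleason polynomial} of period $n$ is $G_{d,0,n}=\prod_{k\mid n}a_k^{\mu(n/k)}$. For $n\geq2$ we define $H_{d,0,n}$ by $H_{d,0,n}(c^{d-1})=G_{d,0,n}(c)$, and we put $G_{2,2,n}=\prod_{k\mid n}(a_{k+1}+c)^{\mu(n/k)}$.
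\end{definition}

The polynomials $G_{d,0,n}$ and $G_{2,2,n}$ belong to a family $G_{d,m,n}\in\Z[c]$. They are monic, and their roots, all simple, are the parameters of the corresponding exact type \cite{HT,BG}. For centers, Question \ref{q} asks whether $H_{d,0,n}$ is irreducible. This is conjectured for $d=2$, where $H_{2,0,n}=G_{2,0,n}$.

Let us recall the earlier work. For Misiurewicz points in prime power degree, Goksel \cite{G1,G2} and Buff, Epstein and Koch \cite{BEK} obtained positive answers in several cases of period at most $3$. For prime $d$ and arbitrary period, Goksel \cite{G2} showed that $G_{d,m,n}$ has no more irreducible factors than $G_{d,0,n}$ has modulo $d$. For $d=2$ this number is asymptotic to $2^{n-1}/n$, see \cite{BFKP}. These arguments use ramification above $d$, and there is none for centers. Buff \cite{Buff} proved that $H_{d,0,3}$ is reducible precisely when $d\equiv1\pmod 6$. There is no degree in which infinitely many Gleason polynomials are known to be irreducible (see \cite{BG}).

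We do not prove the irreducibility conjecture. Note, however, that it makes two assertions about $\operatorname{Spec}\Z[c]/(G_{2,0,n})$. One is global: this scheme is connected. The other can be tested one prime at a time: no two of its irreducible components meet. Our first theorem establishes the global assertion.

\begin{theorem}\label{A}
Let $d$ be a prime and $n\geq1$. If $G_{d,0,n}=AB$ with $A,B\in\Z[c]$ monic and nonconstant, then $|\Res(A,B)|>1$. Equivalently, $\operatorname{Spec}\Z[c]/(G_{d,0,n})$ is connected.
\end{theorem}

Thus any two centers of period $n$ are joined by a chain of centers of period $n$ in which neighbors are either conjugate or congruent modulo a prime ideal.

\begin{corollary}\label{corA}
Let $d$ be a prime and $n\geq2$. If $\Z[c]/(H_{d,0,n})$ is integrally closed in $\Q[c]/(H_{d,0,n})$, then $H_{d,0,n}$ is irreducible. If $\Disc(H_{d,0,n})$ is square-free, then $H_{d,0,n}$ is irreducible and its Galois group is the full symmetric group.
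\end{corollary}

\begin{proof}
Suppose that $H_{d,0,n}=AB$ nontrivially. Theorem \ref{A}, applied to $A(c^{d-1})$ and $B(c^{d-1})$, gives $|\Res(A,B)|>1$. This number is the index of $\Z[c]/(AB)$ in $\Z[c]/(A)\times\Z[c]/(B)$, and its square divides the discriminant. So both hypotheses fail. When the discriminant is square-free, every nontrivial inertia group is generated by a transposition. The inertia groups generate the Galois group by Minkowski's theorem, and a transitive group generated by transpositions is symmetric.
\end{proof}

\begin{example}
In Theorem \ref{A}, connectedness cannot be replaced by irreducibility. In Buff's example $H_{7,0,3}=c(c+1)^7+1$, the factor $c^2+c+1$ and its cofactor have resultant $19$. The two components meet above $19$ and nowhere else.
\end{example}

Our main theorem says that the components would in fact have to meet a great deal. Put
$$\eta_n=\sqrt n\,(\log n)^2.$$

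\begin{theorem}\label{B}
Let $d$ be a power of a prime $p$, and let $n\geq3$. Suppose that $G_{d,0,n}=AB$, where $A,B\in\Z[c]$ are monic of degrees $N_A,N_B\geq0$, and put $N=N_A+N_B$. Then, with constants depending only on $d$,
\begin{align*}
\textup{(a)}\qquad&\log|\Res(A,B)|\geq\frac{N_AN_B}{N}\left(\frac{n\log p}{\varphi(d)}-O(\eta_n)\right),\\
\textup{(b)}\qquad&\log|\Res(A,B)|+\log|\Disc(A)|=N_A\bigl(n\log d+O(\eta_n)\bigr).
\end{align*}
In particular, $\log|\Disc(G_{d,0,n})|\sim Nn\log d$ as $n\to\infty$.
\end{theorem}

Here $\varphi$ is Euler's function. For comparison, split the complex roots into two sets of sizes $N_A$ and $N_B$ in all possible ways. The mean of the logarithm of the absolute resultant is $\frac{N_AN_B}{N(N-1)}\log|\Disc(G_{d,0,n})|$. For $d=2$, the bound (a) is asymptotic to this mean.

\begin{corollary}\label{corB}
Let $G=G_{2,0,n}$ with $n\geq 3$, and let $N=\deg G$.
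\begin{enumerate}
\item[(a)] A monic factor $A\in\Z[c]$ of $G$ of degree $sN>0$ satisfies $|\Disc(A)|^{1/\deg A}\leq 2^{sn+O(\eta_n)}$.
\item[(b)] If the product of the primes dividing $\Disc(G)$ to an odd power is $|\Disc(G)|^{\theta}$, then $G$ has an irreducible factor of degree at least $(\theta-O(\eta_n/n))N$.
\item[(c)] If $G$ is reducible, then $\Disc(G)$ is divisible by a square of size at least $2^{(1-o(1))n^2}$.
\end{enumerate}
\end{corollary}

The same method applies to the Misiurewicz polynomial $G_{2,2,n}$. It replaces the exponential bound of \cite{G2} by $2$.

\begin{theorem}\label{C}
For all large $n$, the polynomial $G_{2,2,n}$ has at most two irreducible factors. If it has two, then each contains a proportion $\frac12+O(\eta_n/n)$ of the roots and has root discriminant at most $e^{O(\eta_n)}$.
\end{theorem}

\begin{remark}
In both cases, what separates us from irreducibility is a lower bound for the root discriminant of a hypothetical factor. For large $n$, the bound $2^{(1/2+\epsilon)n}$ would suffice for $G_{2,0,n}$, and $2^{\epsilon n}$ would suffice for $G_{2,2,n}$. We are unable to prove either.
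\end{remark}

The idea of the proofs is to lift each center to the $n$ points $(c,a_i)$ of the curve $f^n_{c,d}(x)=x$. Over $\C_p$ this curve contains large discs, each holding $n$ of the lifted points, whose parameters are conjugate under Frobenius. A factorization therefore gives a divisor of degree zero whose self-intersection has a large positive contribution at $p$. By the Hodge index theorem, the other places must compensate for it.

Deducing connectedness from the Hodge index theorem on an arithmetic surface is an idea that we take from Bost \cite{Bost}, and Proposition \ref{discs} is a variant of his argument. Theorem \ref{A} may also be compared with Mazur's theorem that the Hecke algebra of prime level has connected spectrum \cite{Mazur}. Reduction of the critical orbit modulo $p$ goes back to Gleason and underlies \cite{BEK,BFKP,G2}. In Section 3 we use regularized energies as in Favre and Rivera-Letelier \cite{FRL}, and we quantify the transversality argument of Levin \cite{Levin} and Tsujii \cite{Tsujii}, which rests on Thurston's contraction principle.

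We end the introduction with some notation. We abbreviate $f_{c,d}$ to $f$. For a place $v$ of a number field $K$, the absolute value $|\cdot|_v$ on $\C_v$ extends the usual one on $\Q_v$, and $\omega_v=[K_v:\Q_v]/[K:\Q]$. Implied constants depend at most on $d$. We write $y=e^{O(\Theta)}$ to mean $\bigl|\log|y|\bigr|=O(\Theta)$.

\section{Proof of Theorem \ref{A}}

We begin with the form of the Hodge index theorem that we will use. Let $X$ be a smooth, projective, geometrically irreducible curve over a number field $K$. Let $Z\subset X(K)$ be finite, and let $E=\sum_{P\in Z}\nu_PP$ be a divisor of degree zero with rational coefficients. Fix a local parameter $t_P\in K(X)$ at each $P\in Z$.

For each place $v$, let $h_v$ be the N\'eron function of $E$. Up to an additive constant, it is the unique function that is harmonic off $Z$ and for which $h_v+\nu_P\log|t_P|_v$ is harmonic near each $P\in Z$. We denote the value of the latter function at $P$ by $h_v^*(P)$. At a finite place, harmonicity is understood on the Berkovich curve \cite{Zhang,Thuillier}. Concretely, $h_v$ factors through the retraction to a finite metrized graph with one half-line running to each $P\in Z$. It is piecewise affine, its slope is eventually $\nu_P$ on that half-line, and its outgoing slopes add up to zero at every point.

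\begin{theorem}[Faltings \cite{Faltings}, Hriljac \cite{Hriljac}]\label{FH}
The sum $\sum_P\nu_Ph_v^*(P)$ vanishes for almost all $v$, and
$$\sum_v\omega_v\sum_{P\in Z}\nu_Ph_v^*(P)\leq0.$$
\end{theorem}

To recognize the usual statement, clear denominators and choose $\gamma\in K(X)$ such that $\gamma/t_P^{\nu_P}$ takes the value $1$ at each $P\in Z$. The inner sum is the local intersection pairing of $E-\operatorname{div}\gamma$ with $E$. The total is therefore a negative constant times the N\'eron--Tate height of $E$. See also \cite{Gross}.

By a \textbf{disc} at $v$ we mean the image $U\subset X(\C_v)$ of $\{|\xi|_v<1\}$ under an analytic open immersion. Given $P\in Z\cap U$, choose the coordinate so that $\xi(P)=0$, and put
$$g_v(P,Q)=-\log|\xi(Q)|_v\quad(Q\in U,\ Q\neq P),\qquad g_v(P,P)=\log\left|\frac{dt_P}{d\xi}(P)\right|_v.$$
We set $g_v(P,Q)=0$ for $Q\notin U$.

\begin{proposition}\label{discs}
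At each place $v$, choose finitely many pairwise disjoint discs covering $Z$, and put
$$\E_v=\sum_{P,Q\in Z}\nu_P\nu_Q\,g_v(P,Q).$$
If $\E_v=0$ for almost all $v$, then $\sum_v\omega_v\E_v\leq0$. The inequality is strict if $E\neq0$ and the union of the discs is not dense at some archimedean place.
\end{proposition}

\begin{proof}
We show that $\E_v\leq\sum_P\nu_Ph_v^*(P)$ for each $v$. Replacing each disc by $\{|\xi|_v<r\}$ and letting $r\to1$ afterwards, we may assume that its coordinate extends past its boundary. Put
$$\phi=\sum_{Q\in Z}\nu_Q\,g_v(Q,\cdot),\qquad\psi=h_v-\phi.$$
The singularities cancel, so $\psi$ is continuous, piecewise smooth, and harmonic on each disc. Moreover
$$\sum_P\nu_P\psi(P)=\sum_P\nu_Ph_v^*(P)-\E_v.$$
Let $\langle\psi_1,\psi_2\rangle$ be the Dirichlet form. It equals $\frac1{2\pi}\int\nabla\psi_1\cdot\nabla\psi_2$ at an archimedean place, and $\int\psi_1'\psi_2'$ over a sufficiently large graph at a finite place. Green's formula gives $\langle\psi,h_v\rangle=\sum_P\nu_P\psi(P)$. It also gives $\langle\psi,\phi\rangle=0$, because $\psi$ is harmonic on the discs and $\phi$ vanishes outside them. Hence
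$$\sum_P\nu_P\psi(P)=\langle\psi,\psi\rangle\geq0,$$
and Theorem \ref{FH} yields the first claim.

Now let $v$ be archimedean, and let $V$ be a nonempty open set missing the discs. Then $\langle\psi,\psi\rangle\geq\frac1{2\pi}\int_V|\nabla h_v|^2$. This bound does not depend on $r$. It is positive when $E\neq0$, since $h_v$ is then a nonconstant harmonic function on a connected surface.
\end{proof}

We turn to dynamics. From now on $d=p^e$ and $n\geq2$. Put $F(c,x)=f^n(x)-x$, and let $Y$ be the plane curve $F=0$. It has the automorphism $\sigma(c,x)=(c,f(x))$. The closure of the set where $x$ has exact period $n$ and $\partial_xF\neq0$ is a component of $Y$, defined over $\Q$ and irreducible over $\C$. This is due to Bousch \cite{Bousch} for $d=2$; see \cite[Theorem 1.2]{GO} for a proof in all degrees. We take $X$ to be the smooth projective model of this component. By the identity theorem, a disc in the smooth locus of $Y$ that meets this component is a disc of $X$.

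The large $p$-adic discs come from the next lemma. Put
$$R=p^{1/\varphi(d)},\qquad w=f(x)-x.$$

\begin{lemma}\label{padic}
Let $v\mid p$, and let $P\in Y(\C_v)$ have integral coordinates. Then
$$U_P=\{(c,x)\in Y(\C_v):|x|_v<R,\ |w-w(P)|_v<1\}$$
lies in the smooth locus of $Y$, and $x$ maps it isomorphically onto $\{|x|_v<R\}$. Two such sets are equal or disjoint. Moreover $|dc/dx|_v=1$ at $P$.
\end{lemma}

\begin{proof}
We use $(x,w)$ as coordinates on the plane, so that $c=x-x^d+w$. Then $f^i(x)=x+y_i$, where
$$y_0=0,\qquad y_{i+1}=w+y_i^d+\sum_{0<k<d}\binom dkx^ky_i^{d-k}.$$
Fix $1\leq r<R$. We claim that $\kappa=\max_{0<k<d}|\binom dk|_v\,r^k$ is less than $1$. If $p^{e-1}\mid k$, then $p\mid\binom dk$ and $k\leq\varphi(d)$. Otherwise $p^2\mid\binom dk$ and $k<d\leq2\varphi(d)$. This proves the claim.

Let $\mathcal A$ be the ring of power series in $x$ that converge and are bounded by $1$ on $|x|_v\leq r$. Let $\mathfrak a$ be the ideal of those bounded by $\kappa$; it contains $p$. By induction $y_i\in\mathcal A[w]$, and
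$$F=y_n\equiv w+w^d+\dots+w^{d^{n-1}}\pmod{\mathfrak a}.$$
The right side does not involve $x$, and its derivative is $1$ modulo $\mathfrak a$. Since $F(P)=0$, the constant $w(P)$ is a simple root of $F$ modulo $\mathfrak a$. Hensel's lemma lifts it to a root $W\in\mathcal A$. It also shows that, for each value of $x$, the number $W(x)$ is the only root with $|w-w(P)|_v<1$. Letting $r\to R$, we find that $U_P$ is the graph of an analytic function on $|x|_v<R$, along which $\partial_wF\neq0$.

The set $U_P$ depends only on the residue class of $w(P)$. Finally, in the original coordinates we have $\partial_cF\equiv1$ and $\partial_xF\equiv-1$ modulo $p$, which gives the last assertion.
\end{proof}

For the rest of this section and in the next one, $G=G_{d,0,n}$. We have
\begin{equation}\label{modp}
a_i\equiv c+c^d+\dots+c^{d^{i-1}}\pmod p,
\end{equation}
so $a_n$ and $G$ are separable modulo $p$. The following fact is well known \cite{BEK,G1}.

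\begin{lemma}\label{units}
If $G(c)=0$, then $a_1,\dots,a_{n-1}$ and $a_n'(c)/G'(c)$ are algebraic units.
\end{lemma}

\begin{proof}
Let $v$ be a finite place, and let $k\geq1$ be minimal with $|a_k|_v<1$. Then $k\mid n$. Since $f^k(x)\equiv a_k\pmod{x^2}$, we have $|a_{jk}|_v=|a_k|_v$ for all $j\geq1$. Hence $a_k=0$, so $k=n$. The last number is the product of the $G_{d,0,k}(c)$ over the proper divisors $k$ of $n$, and $G_{d,0,k}$ divides $a_k$.
\end{proof}

Consider the $\sigma$-invariant function
$$u=\prod_{i=0}^{n-1}f^i(x)$$
on $X$. For a complex root $c$ of $G$, call $r>0$ an \textbf{admissible radius} if $u$ maps some neighborhood of $(c,0)$ in $X(\C)$ isomorphically onto $\{|u|<r\}$. Given a factorization $G=AB$ into nonconstant monic integer polynomials, we define weights on the roots by
\begin{equation}\label{weights}
\nu_c=\frac{N_B}N\ \text{ if }A(c)=0,\qquad\nu_c=-\frac{N_A}N\ \text{ if }B(c)=0.
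\end{equation}
They satisfy $\sum\nu_c=0$ and $\sum\nu_c^2=N_AN_B/N$. Theorems \ref{A} and \ref{B}(a) both come from the next inequality.

\begin{proposition}\label{main}
If $r(c)$ is an admissible radius for each complex root $c$ of $G$, then
$$\log|\Res(A,B)|>\sum_{G(c)=0}\nu_c^2\,\bigl(n\log R+\log r(c)\bigr).$$
\end{proposition}

\begin{proof}
Let $K$ be the splitting field of $G$. Let $Z$ consist of the $nN$ points $P=(c,a_i(c))$ with $G(c)=0$ and $0\leq i<n$, and put $\nu_P=\nu_c$. At these points $\partial_xF=-1$, so $c$ is a local coordinate. At $(c,0)$ we have $dx/dc=a_n'(c)$. Using $\sigma$, we get
$$\frac{du}{dc}(P)=a_n'(c)\,a_1\cdots a_{n-1}\qquad(P\in Z).$$
We may therefore take $t_P=u$. By Lemma \ref{units}, $|du/dc|_v=|G'(c)|_v$ at $P$ for every finite $v$. We now choose the discs.

\emph{Finite places $v\nmid p$.} By Hensel's lemma, the points of $Y(\C_v)$ congruent to $P=(c,a_i(c))$ form a disc, which projects isomorphically onto the residue class of $c$. The points of $Z$ in it are the $(c',a_i(c'))$ with $G(c')=0$ and $|c-c'|_v<1$. Thus
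$$\sum_Q\nu_Qg_v(P,Q)=\nu_c\log|G'(c)|_v-\sum_{c'\neq c}\nu_{c'}\log|c-c'|_v=\sum_{c'\neq c}(\nu_c-\nu_{c'})\log|c-c'|_v.$$
Multiplying by $\nu_c$ and summing over $P$ gives
$$\E_v=n\sum_{\{c,c'\}}(\nu_c-\nu_{c'})^2\log|c-c'|_v=n\log|\Res(A,B)|_v.$$
The resultant is prime to $p$. So these places contribute $-n\log|\Res(A,B)|$ to $\sum\omega_v\E_v$.

\emph{Places $v\mid p$.} We use the discs $U_P$ of Lemma \ref{padic}. By \eqref{modp}, the value of $w$ at $(c,a_i(c))$ is congruent to $c^{d^i}$. Frobenius permutes the roots of $A$ modulo $v$, and also those of $B$, and all these roots are distinct. It follows that $U_P$ contains exactly one point of $Z$ for each value of $i$, and that these $n$ points have the same weight. For two of them,
$$g_v(P,Q)=\log R-\log|x(P)-x(Q)|_v\geq\log R.$$
Also $g_v(P,P)=\log R$, because $|du/dx|_v=|G'(c)|_v=1$. Hence $\E_v\geq n^2\log R\sum_c\nu_c^2$.

\emph{Archimedean places.} We take the discs given by the radii $r(c)$, together with their images under the powers of $\sigma$. Each is a connected component of a set $\{|u|<r\}$ and contains just one zero of $u$. Two such components are nested or disjoint, so our discs are disjoint. They are not dense, as $u$ is bounded on them. The weights are Galois invariant, so at every archimedean place $\E_v=n\sum_c\nu_c^2\log r(c)$.

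The result now follows from the strict form of Proposition \ref{discs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We may assume $n\geq2$. Let $c_0$ be a root of $G$, and let $\mathcal H$ be its hyperbolic component. This domain is simply connected, and the multiplier of the attracting cycle is a proper map of degree $d-1$ from $\mathcal H$ onto the unit disc \cite{DH,EMS}. By continuing the periodic point $0$, we embed $\mathcal H$ in $X(\C)$. The multiplier is $d^nu^{d-1}$, so $u$ is a proper map of degree one from $\mathcal H$ onto $\{|u|<d^{-n/(d-1)}\}$. Since $d$ is prime, this radius is $R^{-n}$. Proposition \ref{main} now gives $\log|\Res(A,B)|>0$.
\end{proof}

\section{Proof of Theorem \ref{B}}

The hyperbolic component supplies only an exponentially small radius. We will show that much larger radii are admissible, on average over any Galois orbit.

Let $n\geq3$. If the critical orbit of $f$ is bounded, the filled Julia set $K_c$ is a connected compact set of capacity $1$. It contains the critical orbit and lies in $\{|x|\leq2\}$. Its Green function $g_c$ satisfies
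\begin{equation}\label{holder}
g_c(x)\leq\operatorname{dist}(x,K_c)^{1/2}.
\end{equation}
Indeed, by L\"owner's inequality the Riemann map from $\{|z|>1\}$ to $\C\setminus K_c$ has derivative of modulus at least $1-|z|^{-2}$. Integration gives $\operatorname{dist}(x,K_c)\geq e^{g_c(x)}+e^{-g_c(x)}-2\geq g_c(x)^2$.

\begin{lemma}\label{energy}
Let $q$ be a monic polynomial of degree $k$, where $1\leq k\leq n$, whose roots are simple and lie in $K_c$. Put $D(q)=12k\log n-\log|\Disc(q)|$. Then $D(q)\geq0$, and
$$\log|q(x)|\leq2\sqrt n\log n+\frac{D(q)}{2\sqrt n}\qquad(x\in K_c).$$
\end{lemma}

\begin{proof}
We may assume $q(x)\neq0$. Let $\mu$ be the equilibrium measure of $K_c$, and let $\mu_b$ be the uniform probability measure on the circle of radius $n^{-4}$ about $b$. For $0\leq T\leq n$, the measure $\pi=T\mu_x+\sum_{q(b)=0}\mu_b$ has mass $M\leq2n$. The form $I(\pi_1,\pi_2)=\iint\log|y-y'|\,d\pi_1d\pi_2$ is negative semidefinite on measures of mass zero. Applying this to $\pi-M\mu$ and using \eqref{holder}, we get
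$$I(\pi,\pi)\leq2M\int g_c\,d\pi\leq8.$$
On the other hand, $I(\mu_b,\mu_{b'})\geq\log|b-b'|$ and $I(\mu_b,\mu_b)=-4\log n$. Therefore
$$2T\log|q(x)|\leq4(T^2+k)\log n+8-\log|\Disc(q)|\leq4T^2\log n+D(q).$$
Take $T=0$ and $T=\sqrt n$.
\end{proof}

For an interval $J$ of integers, put $q_J(x)=\prod_{j\in J}(x-a_j)$. The next statement is general enough to serve in Section 4 as well.

\begin{proposition}\label{theta}
Let $S\subset\C$ be a finite Galois-stable set of algebraic integers with bounded critical orbit. Let $k\leq n$ and $b\in\Z[c]$. Suppose that $a_1,\dots,a_k,b$ are distinct points of $K_c$ for every $c\in S$. Then there is a function $\Theta\geq\log n$ on $S$, whose mean on each Galois orbit is $O(\eta_n)$, such that
$$\max_{K_c}|q_J|\leq e^{\Theta(c)}\qquad\text{and}\qquad|q_J(b)|\geq e^{-\Theta(c)}$$
for every $c\in S$ and every interval $J\subset\{1,\dots,k\}$.
\end{proposition}

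\begin{proof}
Let $\mathcal D$ be the set of dyadic intervals $[2^ij,2^i(j+1))\cap\Z$, with $i\geq 0$, contained in $J_0=\{1,\dots,k\}$. Put $\ell=1+\log_2n$. Each index lies in at most $\ell$ members of $\mathcal D$, and each interval in $J_0$ is a disjoint union of at most $2\ell$ members. By Lemma \ref{energy}, every $\log|q_J|$ is bounded above on $K_c$ by
$$\Theta_0(c)=4\ell\sqrt n\log n+\frac1{2\sqrt n}\sum_{J'\in\mathcal D}D(q_{J'}).$$
Each $\Disc(q_{J'})$ is a nonzero value of an integer polynomial in $c$, so the mean of $\log|\Disc(q_{J'})|$ on a Galois orbit is nonnegative. Hence the mean of $\Theta_0$ is at most $10\ell\sqrt n\log n$.

Now put $\Theta=2\Theta_0-\log|q_{J_0}(b)|$. Then $\Theta\geq\Theta_0$. By the same integrality argument, the mean of $\Theta$ is at most twice that of $\Theta_0$. Since $J_0\setminus J$ consists of at most two intervals, $\log|q_J(b)|\geq\log|q_{J_0}(b)|-2\Theta_0=-\Theta$.
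\end{proof}

We apply this to the roots of $G$, with $k=n-1$ and $b=0$. Fix a complex root $c$ and write $\Theta=\Theta(c)$. Put
$$\rho_k=\prod_{j=1}^{k-1}\frac1{f'(a_j)}\quad(1\leq k\leq n),\qquad\tau=\sum_{k=1}^n\rho_k.$$
The chain rule gives $a_n'(c)=\tau/\rho_n$, and Proposition \ref{theta} gives
\begin{equation}\label{rho}
d^{j-k}e^{-(d-1)\Theta}\leq|\rho_k/\rho_j|\leq d^{j-k}e^{(d-1)\Theta}\qquad(j\leq k).
\end{equation}

\begin{lemma}\label{trans}
We have $\tau=e^{O(\Theta)}$. Consequently $a_n'(c)=d^ne^{O(\Theta)}$.
\end{lemma}

\begin{proof}
The upper bound for $|\tau|$ follows from \eqref{rho}. For the lower bound we use the pushforward $f_*\phi(y)=\sum_{f(x)=y}\phi(x)/f'(x)^2$. It satisfies (see \cite[Section 2.1]{GO})
$$f_*\frac1x=0,\qquad f_*\frac1{x-a}=\frac1{f'(a)}\left(\frac1{y-f(a)}-\frac1{y-c}\right)\quad(a\neq0).$$
For $\phi(x)=\sum_{k=1}^n\rho_k/(x-a_k)$, these formulas give
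\begin{equation}\label{push}
\phi(y)-f_*\phi(y)=\frac\tau{y-c}.
\end{equation}
The preimage of $\{|y|<4\}$ lies in $\{|x|<3\}$. A change of variables therefore gives $\int_{|y|<4}|f_*\phi|\leq\int_{|x|<3}|\phi|$, where the integrals are with respect to area. By \eqref{push}, $\int_{3<|x|<4}|\phi|=O(|\tau|)$. Integrating over the circles of radius between $3$ and $4$, we obtain for every polynomial $q$
\begin{equation}\label{test}
\bigl|\text{sum of the residues of $q\phi$ in $\C$}\bigr|=O\Bigl(|\tau|\max_{|x|\leq4}|q|\Bigr).
\end{equation}

Let $l_0$ be the least integer with $d^{l_0}\geq8e^{2d\Theta}$. Put $l=\min(l_0,n)$ and $q=\prod_{k=2}^l(x-a_k)$. The sum of the residues is $q(c)+\sum_{k>l}\rho_kq(a_k)$. Since $a_k-c=a_{k-1}^d$, we have
$$|q(c)|=|a_1\cdots a_{l-1}|^d\geq e^{-d\Theta}.$$
The remaining sum is empty if $l=n$. Otherwise its modulus is at most $2d^{-l}e^{d\Theta}\leq\frac14e^{-d\Theta}$. Finally $\max_{|x|\leq4}|q|\leq6^l$ and $l=O(\Theta)$, so \eqref{test} gives the lower bound.
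\end{proof}

We need the inverse function theorem with constants that do not depend on the dimension. We give $\C^k$ the supremum norm.

\begin{lemma}\label{ift}
Let $\Phi$ be a holomorphic map from the ball of radius $\delta$ about $0$ in $\C^k$ to $\C^k$. Suppose that $\Phi(0)=0$, $\|\Phi\|\leq C$ and $\|\Phi'(0)^{-1}\|\leq L$. Then $\Phi$ has a holomorphic right inverse, fixing $0$, on the ball of radius $\delta^2/(32CL^2)$.
\end{lemma}

\begin{proof}
Cauchy's estimate and the Schwarz lemma give $CL\geq\delta$, and $\|\Phi'(z)-\Phi'(0)\|\leq8C\|z\|/\delta^2$ for $\|z\|<\delta/2$. Put $\delta_1=\delta^2/(16CL)$. For $\|y\|<\delta_1/(2L)$, the map $z\mapsto z-\Phi'(0)^{-1}(\Phi(z)-y)$ preserves the closed ball of radius $\delta_1$ and is $\frac12$-Lipschitz there. Its fixed point depends holomorphically on $y$.
\end{proof}

\begin{proposition}\label{radius}
The root $c$ has an admissible radius $r(c)\geq e^{-O(\Theta)}$.
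\end{proposition}

\begin{proof}
Let $\Phi$ be the map of $(c',x_0,\dots,x_{n-1})\in\C^{n+1}$ with components
$$x_0x_1\cdots x_{n-1}\qquad\text{and}\qquad x_{j+1}-x_j^d-c'\quad(0\leq j<n),$$
where $x_n=x_0$. It vanishes at $(c,0,a_1,\dots,a_{n-1})$. On the ball of radius $\delta=e^{-\Theta}/n$ about this point we have $|x_j/a_j-1|\leq1/n$ for $0<j<n$. So $\|\Phi\|=O(1)$ there.

To invert the derivative, we must solve
$$a_1\cdots a_{n-1}\,\dot x_0=\beta,\qquad\dot x_{j+1}=f'(a_j)\dot x_j+\dot c+\epsilon_j\quad(0\leq j<n),$$
where $|\beta|,|\epsilon_j|\leq1$. The first equation gives $|\dot x_0|\leq e^\Theta$. Multiply the equation of index $j$ by $\rho_{j+1}$ and add. Since $f'(a_0)=0$, we find
$$\tau\dot c=\rho_n\dot x_0-\sum_{k=0}^{n-1}\rho_{k+1}\epsilon_k,\qquad\dot x_j=\frac{\rho_n}{\rho_j}\dot x_0-\sum_{k=j}^{n-1}\frac{\rho_{k+1}}{\rho_j}(\dot c+\epsilon_k)\quad(0<j<n).$$
By \eqref{rho} and Lemma \ref{trans}, the inverse of the derivative has norm at most $e^{O(\Theta)}$.

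As $\Theta\geq\log n$, Lemma \ref{ift} gives a right inverse of $\Phi$ on a ball of radius $r\geq e^{-O(\Theta)}$. Its restriction to the first coordinate axis defines a holomorphic map from $\{|t|<r\}$ to $Y(\C)$, through $(c,0)$, along which $u=t$. This map lifts to $X(\C)$, where it is a section of $u$. Hence $r$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
In (a) we may assume that $A$ and $B$ are nonconstant. Insert the radii of Proposition \ref{radius} into Proposition \ref{main}. The weights are constant on Galois orbits, so $\sum\nu_c^2\Theta(c)=O(\eta_nN_AN_B/N)$. This proves (a). For (b), Lemma \ref{units} gives
$$|\Res(A,B)\Disc(A)|=\prod_{A(c)=0}|G'(c)|=\prod_{A(c)=0}|a_n'(c)|,$$
and we apply Lemma \ref{trans} and Proposition \ref{theta}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
Part (a) is the difference of the two estimates in Theorem \ref{B}.

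For (b), let $A_i$ be the irreducible factors of $G$, and let $sN$ be the largest of their degrees. The discriminant of $G$ is $\prod\Disc(A_i)$ times the square of an integer. By (a),
$$\theta\log|\Disc(G)|\leq\sum_i\log|\Disc(A_i)|\leq N\bigl(sn\log2+O(\eta_n)\bigr).$$
Since $\log|\Disc(G)|=N(n\log2+O(\eta_n))$, the claim follows.

For (c), let $\gamma$ be a root of $G$ modulo $2$, of degree $k$ over $\mathbb F_2$. Then $a_{2k}(\gamma)=0$ by \eqref{modp}, so $2k\geq n$ by Lemma \ref{units}. In a nontrivial factorization $G=AB$, both degrees are therefore at least $n/2$, and $N_AN_B/N\geq(1-o(1))n/2$. Now use Theorem \ref{B}(a) and the fact that $\Res(A,B)^2$ divides $\Disc(G)$.
\end{proof}

\section{Proof of Theorem \ref{C}}

In this section $d=2$, $n\geq3$, $G=G_{2,2,n}$ and $N=\deg G$. The curve $X$ is the same as before. The polynomial $G$ divides $\Psi=a_{n+1}+c$. At a root of $G$, the numbers $a_1,\dots,a_{n+1}$ are distinct and nonzero, and the cycle is $-c,a_2,\dots,a_n$. Its multiplier $\lambda_c$ is divisible by $2$, so $\lambda_c\neq1$.

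We have $G\equiv G_{2,0,n}^2\pmod2$. We use one result of Goksel \cite[proof of Theorem 1.4]{G2}: every irreducible factor of $G$ is a square modulo $2$. Since $G_{2,0,n}$ is separable modulo $2$, complementary factors of $G$ are coprime modulo $2$.

Apply Proposition \ref{theta} to the roots of $G$ with $k=n$, once with $b=0$ and once with $b=-c$. Let $\Theta$ be the sum of the two functions. In place of $u$ we use the $\sigma$-invariant function
$$\tilde u=\prod_{i=0}^{n-1}\bigl(f^i(x)+c\bigr).$$
Let $Z$ be the set of the $nN$ points $(c,a_j(c))$ with $G(c)=0$ and $2\leq j\leq n+1$. At a point $P\in Z$ above $c_0$ we use the local parameter $t_P=(c-c_0)/(\lambda_{c_0}-1)$.

\begin{lemma}\label{arch}
For each complex root $c$ of $G$ we have $\Psi'(c)=2^ne^{O(\Theta(c))}$. There are pairwise disjoint discs in $X(\C)$, one about each $P\in Z$, such that $g_\infty(P,P)\geq-n\log2-O(\Theta(c))$ when $P$ lies above $c$.
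\end{lemma}

\begin{proof}
Define $\rho_k$ as before, now for $1\leq k\leq n+1$. Then \eqref{rho} holds, and $\lambda_c=-1/\rho_{n+1}$. Put
$$\tau=\rho_{n+1}+\sum_{k=1}^{n+1}\rho_k=\rho_{n+1}\Psi'(c),\qquad\phi(x)=\frac{\rho_{n+1}}{x-c}+\sum_{k=1}^{n+1}\frac{\rho_k}{x-a_k}.$$
The pushforward kills $\frac1{x-c}+\frac1{x+c}$. So \eqref{push} holds again, and hence so does \eqref{test}. Let $l_0$ be as in the proof of Lemma \ref{trans}. If $l_0\leq n$, we use the same polynomial $q$ as there; the additional residue $\rho_{n+1}q(c)$ has modulus at most $\frac18e^{-2\Theta}$. If $l_0>n$, then $n=O(\Theta)$ and we use $q=q_{\{1,\dots,n\}}$; the sum of the residues is then $\rho_{n+1}q(-c)=e^{O(\Theta)}$. In both cases $\tau=e^{O(\Theta)}$, which proves the first claim.

Next, consider the map $\Phi$ of $(c',x_1,\dots,x_n)$ with components
$$\prod_{j=1}^n(x_j+c')\qquad\text{and}\qquad x_{j+1}-x_j^2-c'\quad(1\leq j\leq n),$$
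where $x_{n+1}=x_1$. It vanishes at $(c,-c,a_2,\dots,a_n)$. We have $|a_j+c|\geq e^{-\Theta}$ for $2\leq j\leq n$, and $\Pi=\prod_{j=2}^n(a_j+c)=e^{O(\Theta)}$ with $|\Pi|\leq e^\Theta$. So $\|\Phi\|=O(1)$ on the ball of radius $e^{-\Theta}/n$. The linearized equations, added up as in Proposition \ref{radius}, give
\begin{gather}
\Pi\,(\dot x_1+\dot c)=\beta,\qquad(1+\rho_{n+1})(\dot x_1+\dot c)=\tau\dot c+\sum_{k=1}^n\rho_{k+1}\epsilon_k,\label{lin}\\
\dot x_j=\frac{\rho_{n+1}}{\rho_j}\dot x_1-\sum_{k=j}^n\frac{\rho_{k+1}}{\rho_j}(\dot c+\epsilon_k)\qquad(2\leq j\leq n).\notag
\end{gather}
Thus the inverse of the derivative has norm at most $e^{O(\Theta)}$. By Lemma \ref{ift}, $\tilde u$ maps a neighborhood of $(c,-c)$ in $X(\C)$ isomorphically onto a round disc about $0$ of radius at least $e^{-O(\Theta)}$. These neighborhoods and their images under the powers of $\sigma$ are disjoint, for the reason given in Proposition \ref{main}. Finally, \eqref{lin} with all $\epsilon_k=0$ shows that
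$$\frac{d\tilde u}{dt_P}(P)=-\Pi\,\Psi'(c)=2^ne^{O(\Theta)}.$$
This gives the bound for $g_\infty(P,P)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $G=AB$ with $A,B\in\Z[c]$ monic and nonconstant. We use the weights \eqref{weights} and apply Proposition \ref{discs} over the splitting field of $G$. Put $\Sigma=\sum_{P\in Z}\nu_P^2=nN_AN_B/N$.

\emph{Archimedean places.} Lemma \ref{arch} gives $\E_v\geq-(n\log2+O(\eta_n))\Sigma$.

\emph{Places $v\mid2$.} We use Lemma \ref{padic}, where now $R=2$. The roots of $G$ modulo $v$ are all double, so each $U_P$ contains two points of $Z$ for each of the $n$ values of $j$. These $2n$ points have the same weight, because their parameters reduce to one Frobenius orbit and $A,B$ are coprime modulo $2$. Also $|dt_P/dx|_v=1$ at $P$. Hence $\E_v\geq(2n\log2)\Sigma$.

\emph{Odd places.} For $P\in Z$, put $\delta=\max(|\partial_cF(P)|_v,|\partial_xF(P)|_v)$. Then $0<\delta\leq1$, since $\partial_xF(P)=\lambda_c-1$. Choose $\varpi\in\C_v$ with $|\varpi|_v=\delta$. The polynomial $\varpi^{-2}F(P+\varpi(\xi_1,\xi_2))$ has integral coefficients and no constant term, and one of its linear coefficients is a unit. By Hensel's lemma, the points of $Y(\C_v)$ at distance less than $\delta$ from $P$ form a disc. Its coordinate $\xi$ is $\xi_1$ if $|\partial_xF(P)|_v=\delta$, and $\xi_2$ otherwise. The gradient of $F$ has norm $\delta$ throughout this disc, so two such discs are equal or disjoint.

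For either choice of $\xi$ we have $|dc/d\xi|_v=|\lambda_c-1|_v$ at $P$, so $g_v(P,P)=0$. In particular $\E_v=0$ for almost all $v$. Pairs of points with the same weight contribute nonnegative terms to $\E_v$. Now let $P$ lie above a root $c_0$ of $A$. The function $B(c)$ is bounded by $1$ on the disc of $P$, and it vanishes at every $Q\in Z$ of negative weight. By the Schwarz lemma,
$$\sum_{\nu_Q<0}g_v(P,Q)\leq-\log|B(c_0)|_v.$$
Summing over these $P$, we obtain
$$\E_v\geq\frac{2N_AN_B}{N^2}\,n\log|\Res(A,B)|_v=\frac{2\Sigma}N\log|\Res(A,B)|_v.$$

Proposition \ref{discs} and the product formula now give
\begin{equation}\label{lower}
\log|\Res(A,B)|\geq\frac N2\bigl(n\log2-O(\eta_n)\bigr).
\end{equation}
On the other hand, at a root of $G$ the quotient $\Psi'(c)/G'(c)$ is a nonzero value of the integer polynomial $\Psi/G$. So Lemma \ref{arch} gives
\begin{equation}\label{upper}
\log|\Res(A,B)|+\log|\Disc(A)|\leq\sum_{A(c)=0}\log|\Psi'(c)|\leq N_A\bigl(n\log2+O(\eta_n)\bigr).
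\end{equation}
Since $|\Disc(A)|\geq1$, we conclude that $N_A\geq(\frac12-O(\eta_n/n))N$. This holds for every nonconstant proper factor, so there are at most two irreducible factors when $n$ is large. Applying it to $B$ as well, we get $N_A=(\frac12+O(\eta_n/n))N$. Then \eqref{lower} and \eqref{upper} give $\log|\Disc(A)|=O(N\eta_n)$, and the same holds for $B$.
\end{proof}

\end{document}
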